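\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{theorem}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\re}{\operatorname{Re}}
\begin{document}
\title[Complements of dual hypersurfaces]{On the hyperbolic embedding of complements of dual hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X\subset\PP^N$, $N\geq 2$, be a non-singular complex hypersurface of degree $d\geq 2$. Its tangent hyperplanes form an irreducible hypersurface $\check X$ in the dual projective space $\check\PP^N$, and $U=\check\PP^N\setminus\check X$ parametrizes the non-singular hyperplane sections of $X$. For $d=2$ the manifold $U$ is homogeneous. We will show that in all other cases it is hyperbolic, uniformly up to the boundary. No assumption of genericity is made, and the degree may be small compared with the dimension. We write $\Delta$ for the unit disk.

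\begin{theorem}\label{main}
For every non-singular hypersurface $X\subset\PP^N$ of degree $d\geq3$ the complement $U$ of the dual variety is hyperbolically embedded in $\check\PP^N$. That is, there is a constant $C$ such that $\|\gamma'(0)\|\leq C$ for all holomorphic maps $\gamma:\Delta\to U$, where $\|\ \|$ is the Fubini-Study metric.
\end{theorem}

\begin{corollary}\label{cor} Under the assumptions of \ref{main}:
\begin{enumerate}
\item[a)] $U$ is complete hyperbolic in the sense of Kobayashi.
\item[b)] If $S$ is a normal crossing divisor in a complex manifold $Y$, then every holomorphic map $Y\setminus S\to U$ extends to a holomorphic map $Y\to\check\PP^N$.
\item[c)] There is a constant $C'$ such that for every projective curve $Y$ of genus $g$ and every finite set $S\subset Y$, the non-constant morphisms $Y\setminus S\to U$ have degree at most $C'\cdot(2g-2+\#S)$.
\item[d)] Every subvariety of $U$ is of logarithmic general type.
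\end{enumerate}
\end{corollary}

Complements of dual varieties were among the first examples of hyperbolic complements of irreducible divisors. For plane curves they were studied by M. Green \cite{Gre}, by J. Carlson and M. Green \cite{C-G}, by H. Grauert and U. Peternell \cite{G-P} and by G. Dethloff and M. Zaidenberg \cite{D-Z}, and we claim nothing new for $N=2$. As far as we know, the problem has been open for $N\geq3$. The results on general hypersurfaces of high degree (see \cite{B-D}) do not apply to $\check X$, which is singular in codimension one.

E. Viehweg and K. Zuo \cite{V-Z} used the curvature of Hodge bundles of auxiliary cyclic coverings to prove the Brody hyperbolicity of moduli stacks of canonically polarized manifolds. C. Wei and L. Wu \cite{W-W} adapted the construction to pairs of logarithmic general type, and for $d>N$ their theorem gives \ref{cor}, d). In both articles the positivity comes from pluricanonical forms, and for $d<N$ the pair consisting of $X$ and a hyperplane section has none. J. Carlson and D. Toledo \cite{C-T} used cyclic coverings to study discriminants in all degrees. Infinitesimal Torelli arguments, as in their article, can be applied to the coverings of section 2, and they yield the Kobayashi hyperbolicity of $U$. They say nothing about disks which approach $\check X$, and the control of those is the main point of \ref{main}.

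We only treat hypersurfaces. In higher codimension the complement of the dual variety need not be hyperbolic, even modulo automorphisms (see \ref{ex}), and we have no answer to the following question.

\begin{question}
Does \ref{main} hold for all non-singular complete intersections of degree at least three which are not contained in a hyperplane?
\end{question}

The plan of the proof is explained in the first section, after a reduction step.

\section{Reduction to a bounded potential}

Let $V=\C^{N+1}$ with the standard hermitian norm, let $\PP^N$ be the space of lines in $V$, and let $F$ be an equation of $X$. We write $W=V^\vee\setminus\{0\}$, and $h_\ell$ for the hyperplane defined by $\ell\in W$. Let $D\subset W$ be the preimage of $\check X$ and let $W_0=W\setminus D$. So $\ell$ lies in $W_0$ if and only if $X+h_\ell$ is a normal crossing divisor.

\begin{proposition}\label{pot}
There exist constants $b>0$ and $C>0$ and a real $C^\infty$ function $\varphi$ on $W_0$ with:
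\begin{enumerate}
\item[i)] For every holomorphic map $\gamma:\Delta\to W_0$
$$0\leq \partial_t\partial_{\bar t}(\varphi\circ\gamma)\leq C\cdot(1-|t|^2)^{-2}.$$
\item[ii)] $|\varphi(\ell)-2b\log\|\ell\||\leq C$ for all $\ell\in W_0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of \ref{main}, assuming \ref{pot}]
If the derivatives are not bounded, Brody's reparametrization lemma (see \cite{Kob}, 3.6) gives holomorphic maps $\gamma_k$ from disks of radius $R_k\to\infty$ to $U$, which converge locally uniformly to a non-constant map $\gamma:\C\to\check\PP^N$. Choose holomorphic liftings $\tilde\gamma_k$ to $W_0$. By i) and by Jensen's formula, for $r\leq R_k/2$ the mean value of $\varphi\circ\tilde\gamma_k$ on the circle of radius $r$ exceeds its value at $0$ by at most a constant, independent of $k$ and $r$. By ii) the characteristic functions
$$T(r,\gamma_k)=\frac1{2\pi}\int_0^{2\pi}\log\|\tilde\gamma_k(re^{i\vartheta})\|\,d\vartheta-\log\|\tilde\gamma_k(0)\|$$
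are then uniformly bounded for $r\leq R_k/2$. Passing to the limit, $T(r,\gamma)$ is bounded. Hence $\gamma$ is constant, a contradiction.
\end{proof}

The parts a) and b) of \ref{cor} hold for every hyperbolically embedded complement of a hypersurface (\cite{Kob}, 3.3 and 6.3). For c), the pullback of the Fubini-Study form is bounded by a fixed multiple of the Poincar\'e form of $Y\setminus S$, and one applies the Gau\ss-Bonnet formula. Part d) will be shown in section 5.

\begin{example}\label{ex}
Embed $\PP^2\times\PP^1$ by $\sO(d,1)$, with $d\geq3$. A hyperplane is given by two ternary forms $A$ and $B$ of degree $d$, and it is not tangent if and only if $A=B=0$ consists of $d^2$ distinct points. Take
$$A=\prod_{j=1}^d(x-jz)\quad\mbox{and}\quad B=y^d-P_t(x,z),$$
where $P_t$ is the form of degree $d$, divisible by $z$, with $P_t(1,1)=t$ and $P_t(j,1)=1$ for $2\leq j\leq d$. This defines a morphism from $\C^*$ to the complement of the dual variety. The zeros with $j\geq2$ do not depend on $t$ and contain four points in general position. Hence each orbit of the automorphism group is met for only finitely many $t$.
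\end{example}

The function $\varphi$ will be the negative logarithm of a Hodge norm. In section 2 we take an $m$-th root of $\ell$ on the affine hypersurface $F=1$, and we find a variation of Hodge structures on $W_0$ whose first Hodge bundle is generated by one explicit form. This gives i), with $b=1/m$, for every $m\geq2$. In section 3 the norm of this form is written as an oscillatory integral. The integral makes sense for real $b$, and for $b=0$ it is a non-zero constant. In section 4 we show that for small $b$ it remains bounded along one pencil through any given tangent hyperplane. Here $d\geq3$ is needed. In section 5 the curvature estimate i) is used to pass from this information on pencils to the two-sided bound ii).

\section{Cyclic coverings and their Hodge bundles}

Fix an integer $m\geq2$ and put
$$b=\frac1m\quad\mbox{and}\quad a=\frac{N+1-b}{d}.$$
Neither number is an integer. For $\ell\in W_0$ consider
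$$M_\ell=\{(x,z)\in V\times\C;\ F(x)=1,\ z^m=\ell(x)\}.$$
The group $\mu_{md}$ acts by $(x,z)\mapsto(\zeta^mx,\zeta z)$, and
$$M_\ell\setminus\{z=0\}\longrightarrow\PP^N\setminus(X\cup h_\ell)$$
is an \'etale covering with this Galois group. Writing $dx$ for the standard holomorphic volume form on $V$, we put
$$\omega_\ell=z^{-1}\cdot\frac{dx}{dF}.$$
This is an eigenform for the character $\chi(\zeta)=\zeta^{m(N+1)-1}$. Let $\V_\ell$ be the $\chi$-eigenspace of $H^N(M_\ell,\C)$.

The character $\chi$ defines a unitary local system $\LL$ of rank one on $\PP^N\setminus(X\cup h_\ell)$. Differential forms with values in $\LL$ are locally $F^{-a}\ell^{-b}$ times single valued forms, so the monodromy of $\LL$ is non-trivial around $X$ and around $h_\ell$. Therefore $j_!\LL=Rj_*\LL$ for the inclusion $j$ into $\PP^N$. The cohomology of $\LL$ coincides with its cohomology with compact supports, and it is concentrated in degree $N$, where it is $\V_\ell$.

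It is also the $\chi$-part of the cohomology of the normalization of $\PP^N$ in $M_\ell$. Those normalizations form a projective family over $W_0$, with locally constant quotient singularities. Hence the $\V_\ell$ form a complex variation of Hodge structures $\V$ of weight $N$, polarized by the hermitian intersection form $Q$. It has regular singularities and quasi-unipotent local monodromies (see \cite{Del}).

\begin{lemma}\label{top}
The smallest non-zero step of the Hodge filtration of $\V$ has rank one, and it is generated at every point of $W_0$ by the class of $\omega_\ell$.
\end{lemma}

\begin{proof}
We use the following theorem of J. Steenbrink \cite{St1}. Let $G$ be a polynomial in $N+1$ variables $y_j$ with an isolated critical point, weighted homogeneous of degree one for weights $w_j>0$. For a monomial $y^\beta$ put $l(\beta)=\sum(\beta_j+1)w_j$. If $y^\beta$ runs through a basis of the Jacobian ring, the forms $y^\beta dy/dG$ with $l(\beta)\notin\Z$ give a basis of the part of $H^N(\{G=1\},\C)$ where the monodromy has eigenvalues different from $1$. The eigenvalue of such a form is determined by $l(\beta)$ modulo $\Z$, and the $p$-th step of the Hodge filtration is spanned by the forms with $l(\beta)<N+1-p$.

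Choose linear coordinates with $x_0=\ell$, and let $G=F(z^m,x_1,\ldots,x_N)$, so that $M_\ell=\{G=1\}$. Since $X$ and $X\cap h_\ell$ are non-singular, $G$ has an isolated critical point. The weights are $1/md$ for $z$ and $1/d$ for the $x_j$, and the monodromy is induced by a generator of $\mu_{md}$. Up to a constant factor
$$\omega_\ell=z^{m-2}\cdot\frac{dz\wedge dx_1\wedge\cdots\wedge dx_N}{dG},$$
and for the monomial $z^{m-2}$ one has $l=a$. It is non-zero in the Jacobian ring, because its weight is smaller than the weights of the partial derivatives of $G$. If a monomial satisfies $l\equiv a$ modulo $\Z$, then $md\cdot l\equiv-1$ modulo $m$. So the exponent of $z$ is congruent to $m-2$ modulo $m$, and the monomial is divisible by $z^{m-2}$. Either it is equal to $z^{m-2}$, or $l\geq a+1$.
\end{proof}

By \ref{top} the square of the Hodge norm of $\omega_\ell$ is $|Q(\omega_\ell,\omega_\ell)|>0$. We define
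$$\varphi(\ell)=-\log|Q(\omega_\ell,\omega_\ell)|.$$
For $\sigma\in\C^*$ the map $(x,z)\mapsto(x,\sigma z)$ identifies $M_\ell$ with $M_{\sigma^m\ell}$. Hence
\begin{equation}\label{hom}
\varphi(\lambda\ell)=\varphi(\ell)+2b\log|\lambda|\quad\mbox{for }\lambda\in\C^*.
\end{equation}

\begin{lemma}\label{curv}
The function $\varphi$ satisfies \ref{pot}, i).
\end{lemma}

\begin{proof}
Let $\theta$ be the Higgs field of $\gamma^*\V$. The curvature formula for the first Hodge bundle reads
$$\partial_t\partial_{\bar t}(\varphi\circ\gamma)=\frac{\|\theta(\partial_t)\omega\|^2}{\|\omega\|^2}.$$
The holomorphic sectional curvature of a period domain in horizontal directions is bounded above by a negative constant \cite{G-S}. So the Ahlfors-Schwarz lemma bounds $\|\theta(\partial_t)\|^2$ by $C(1-|t|^2)^{-2}$, where $C$ only depends on the Hodge numbers.
\end{proof}

\section{An integral formula for the Hodge norm}

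From now on $b$ may be any real number with $0\leq b<1$, and $a=(N+1-b)/d$. For $\ell\in W_0$ we consider, for the Lebesgue measure on $V$,
$$E_b(\ell)=\lim_{\epsilon\to0^+}\int_V e^{i\re F(x)}\,|\ell(x)|^{-2b}\,e^{-\epsilon\|x\|^2}.$$
Let $T_a$ be the tempered distribution on $\C$ given by the Fourier transform
$$T_a(u)=\frac1d\int_\C e^{i\re(\xi u)}|\xi|^{2a-2}\,d^2\xi.$$
It depends holomorphically on $a$ for $\re a>0$. For $a\notin\Z$ one has
$$T_a(u)=\frac{\pi\,4^a\,\Gamma(a)}{d\cdot\Gamma(1-a)}\,|u|^{-2a},$$
where the distribution $|u|^{-2a}$ is defined by analytic continuation in $a$. If $u$ is a complex valued $C^\infty$ function on a manifold, submersive along its zero set, then $T_a(u)$ is defined. For a $C^\infty$ function $\rho$ without zeros, $T_a(\rho u)=|\rho|^{-2a}T_a(u)$, again by analytic continuation.

\begin{lemma}\label{proj}
The limit $E_b(\ell)$ exists. For a suitably normalized Fubini-Study measure $\mu$,
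\begin{equation}\label{formula}
E_b(\ell)=\int_{\PP^N}T_a(F(e))\,|\ell(e)|^{-2b}\,d\mu,
\end{equation}
where $e$ is a local unitary frame of the tautological line bundle.
\end{lemma}

\begin{proof}
Write $x=r\cdot e$ with $r\in\C$. The Lebesgue measure becomes $|r|^{2N}d^2r\,d\mu$. After the substitution $\xi=r^d$ the integral over $r$ is $|\ell(e)|^{-2b}$ times
$$\frac1d\int_\C e^{i\re(\xi u)}|\xi|^{2a-2}e^{-\epsilon|\xi|^{2/d}}\,d^2\xi,\qquad u=F(e).$$
As a function of $u$ this converges to $T_a$ in the sense of distributions, and locally uniformly for $u\neq0$. Near a point of $X$ the function $u$ is part of a $C^\infty$ coordinate system. Near a point of $X\cap h_\ell$ the same holds for the pair $(u,\ell(e))$. So after applying a partition of unity and integrating over the other coordinates, one is left with a test function in $u$.
\end{proof}

\begin{lemma}\label{norm}
For $b=1/m$ there is a constant $\kappa>0$ with
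$$|E_b(\ell)|=\kappa\cdot|Q(\omega_\ell,\omega_\ell)|\quad\mbox{for all }\ell\in W_0.$$
\end{lemma}

\begin{proof}
Let $\sA^\bullet$ be the complex of sheaves on $\PP^N$ of $\LL$-valued forms which locally are $F^{-a}\ell^{-b}(F\ell)^{-k}$ times a $C^\infty$ form, for some $k$. By Dolbeault's lemma it is a fine resolution of the meromorphic de Rham complex of $\LL$, hence by \cite{Del}, II.3, of $Rj_*\LL=j_!\LL$. So we can write
$$\omega_\ell=\omega_c+d\eta,$$
where $\eta$ is a global section of $\sA^{N-1}$ and where $\omega_c$ is closed, with compact support in the complement of $X\cup h_\ell$. Up to a constant, $Q(\omega_\ell,\omega_\ell)$ is the integral of $\omega_c\wedge\bar\omega_c$.

Let $u$ and $v$ be local equations of $X$ and $h_\ell$. Since $a,b\notin\Z$, the distributions
$$|u|^{-2a}|v|^{-2b}u^p\bar u^qv^{p'}\bar v^{q'},\qquad p,q,p',q'\in\Z,$$
are defined by analytic continuation in $a$ and $b$, and they are differentiated by the usual rules. This defines a regularized integral for products of sections of $\sA^\bullet$ and of $\bar\sA^\bullet$, which satisfies Stokes' formula. The difference
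$$\omega_\ell\wedge\bar\omega_\ell-\omega_c\wedge\bar\omega_c=d\big(\eta\wedge\bar\omega_\ell+(-1)^N\omega_c\wedge\bar\eta\big)$$
therefore has regularized integral zero. Finally $\omega_\ell\wedge\bar\omega_\ell$ is a constant multiple of $|F(e)|^{-2a}|\ell(e)|^{-2b}d\mu$. By (\ref{formula}) its regularized integral is a non-zero constant multiple of $E_b(\ell)$.
\end{proof}

\begin{lemma}\label{nonzero}
The number $E_0=E_0(\ell)$, which is independent of $\ell$, is non-zero.
\end{lemma}

\begin{proof}
The polynomial $F(x)+y^d$ defines a non-singular hypersurface in $\PP^{N+1}$, transversal to the hyperplane $y=0$. By \ref{top} and \ref{norm}, applied to this pair and to $m=2$,
$$\lim_{\epsilon\to0^+}\ \int_Ve^{i\re F(x)}e^{-\epsilon\|x\|^2}\cdot\int_\C e^{i\re y^d}|y|^{-1}e^{-\epsilon|y|^2}\neq0.$$
The first factor converges to $E_0$, and the second one to the finite number $T_{1/2d}(1)$.
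\end{proof}

\section{Tangent hyperplanes}

For a germ $g$ of a holomorphic function with an isolated critical point and critical value zero, let $\alpha(g)$ denote the minimal exponent, i.e.\ the smallest spectral number. It is normalized to be the sum of the weights if $g$ is weighted homogeneous of degree one. Equivalently $-\alpha(g)$ is the largest root of the reduced Bernstein polynomial $\tilde b_g(s)=b_g(s)/(s+1)$. It only depends on the germ of the hypersurface $g=0$, and it can only increase at the singular points of a small deformation (\cite{Var}, \cite{St2}).

\begin{lemma}\label{exp}
For $\ell_0\in D$ the hypersurface $X\cap h_{\ell_0}$ of $h_{\ell_0}$ has finitely many singular points, and their minimal exponents are at least $(N-1)/d$.
\end{lemma}

\begin{proof}
Let $\ell_0=x_0$. At a singular point $\partial F/\partial x_j$ vanishes for all $j\geq1$, hence $\partial F/\partial x_0$ does not. So the singular locus is projective and affine, hence finite.

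Choose a general hyperplane at infinity in $h_{\ell_0}$. The affine equation $p(z_1,\ldots,z_{N-1})$ of $X\cap h_{\ell_0}$ then has a leading form $p_d$ with an isolated critical point, and $\alpha(p_d)=(N-1)/d$. The polynomials $s^dp(z/s)$ form a deformation of $p_d$. For $s\neq0$ their zero sets have the same singularities as $X\cap h_{\ell_0}$, and those tend to the origin for $s\to0$.
\end{proof}

We need the following known estimate for complex oscillatory integrals.

\begin{lemma}\label{osc}
Let $g$ be as above and let $\alpha<\alpha(g)$. For a small compact neighborhood $K$ of the critical point there exist $k$ and $C$ such that
$$\Big|\int\psi\cdot e^{i\re(\lambda g)}\Big|\leq C\,\|\psi\|_{C^k}\,(1+|\lambda|)^{-2\alpha}$$
for all $\lambda\in\C$ and all $C^\infty$ functions $\psi$ with support in $K$.
\end{lemma}

\begin{proof}
After rescaling $\lambda$, the integral is $J_\psi(\lambda)=\int\psi\,e^{\lambda g-\bar\lambda\bar g}$. It is the Fourier transform of the integral of $\psi$ along the fibres of $g$. By D. Barlet's theorem \cite{Bar} it has an asymptotic expansion, which may be differentiated term by term, in the functions $\lambda^{-\beta}\bar\lambda^{-\beta'}(\log|\lambda|)^j$. The exponents $\beta,\beta'$ lie in a discrete set of non-negative rational numbers, independent of $\psi$.

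By \cite{Sai}, 0.3, the polynomial $\tilde b_g$ is the microlocal Bernstein polynomial of $g$. This means that
$$\tilde b_g(\lambda\partial_\lambda)\,e^{\lambda g}=\lambda^{-1}P\,e^{\lambda g},$$
where $P$ is a polynomial in $\lambda\partial_\lambda$ and $\lambda^{-1}$ whose coefficients are holomorphic differential operators in the variables of $g$. Multiply with $\psi\,e^{-\bar\lambda\bar g}$ and integrate by parts. One finds that the smallest exponent $\beta$ which occurs for some $\psi$ satisfies $\tilde b_g(-\beta)=0$. Hence $\beta\geq\alpha(g)$ for all terms, and by conjugation $\beta'\geq\alpha(g)$ as well. This gives the decay for each $\psi$, and the uniform estimate follows from the Banach-Steinhaus theorem.
\end{proof}

Let $D_1\subset D$ be the set of those $\ell$ for which the singular locus of $X\cap h_\ell$ is one ordinary double point. It is Zariski open and dense in the irreducible hypersurface $D$, and it is non-singular (\cite{D-K}, XVII). Its tangent space at $\ell$ consists of the linear forms vanishing at the double point.

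\begin{proposition}\label{pencil} Let $\ell_0\in D$.
\begin{enumerate}
\item[a)] There exist $\ell_1\in W$ and $\delta>0$ such that $\ell_t=\ell_0+t\ell_1$ lies in $W_0$ for $0<|t|<\delta$, and such that $E_b(\ell_t)$ extends to a continuous function of $(b,t)$ for $0\leq b\leq\frac13$ and $|t|<\delta$.
\item[b)] If $\ell_0\in D_1$, then $E_b(\ell)$ extends to a continuous function of $(b,\ell)$ for $0\leq b\leq\frac13$ and for $\ell$ in a neighborhood of $\ell_0$ in $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) Choose $\ell_1$ such that it vanishes at none of the singular points of $X\cap h_{\ell_0}$. Outside of small neighborhoods of those points, $h_{\ell_t}$ is transversal to $X$ for all small $t$, including $t=0$. We apply a partition of unity to (\ref{formula}). The contribution of the transversal part is continuous in $(b,t)$, so it remains to consider a neighborhood of one singular point.

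On the affine space $\ell_1=1$ choose affine coordinates $(\ell_0,z_1,\ldots,z_{N-1})$ centered at this point. Locally $X$ is a graph $\ell_0=g(z)$, where $g$ is an equation of $X\cap h_{\ell_0}$, with the origin as its only critical point. For $u=\ell_0-g(z)$ one has
$$X=\{u=0\}\quad\mbox{and}\quad\ell_t=t+g(z)+u.$$
In particular $\ell_t\in W_0$ for small $t\neq0$. The contribution to (\ref{formula}) is
$$I(b,t)=\int T_a(u)\,\rho(u,z)\,|t+g(z)+u|^{-2b},$$
for a test function $\rho$ which is independent of $t$ and depends smoothly on $b$.

Let $\tau$ be the direct image of the distribution $T_a(u)\rho$ under the map $g+u$. It has compact support, it is $C^\infty$ outside of $0$, and $I(b,t)$ is the value at $-t$ of the convolution of $\tau$ with $|w|^{-2b}$. The function $|w|^{-2b}$ is the Fourier transform of the measure $\nu_b$, where
$$\nu_b=\frac{\Gamma(1-b)}{\pi\,4^b\,\Gamma(b)}\,|\lambda|^{2b-2}\,d^2\lambda\quad\mbox{for }b>0,$$
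and where $\nu_0$ is the Dirac measure. These measures depend continuously on $b\in[0,\frac13]$, when tested against continuous functions with compact support. Hence
\begin{equation}\label{four}
I(b,t)=\int_\C e^{i\re(\lambda t)}\,\hat\tau(\lambda)\,d\nu_b(\lambda),
\end{equation}
provided the right hand side converges absolutely. Here
$$\hat\tau(\lambda)=\int\psi_\lambda(z)\,e^{i\re(\lambda g(z))},\qquad
\psi_\lambda(z)=\frac1d\int_\C|\xi|^{2a-2}\,\hat\rho(\lambda+\xi,z)\,d^2\xi,$$
and $\hat\rho$ is the Fourier transform of $\rho$ in the variable $u$. Since $\hat\rho$ is rapidly decreasing and $a>0$, the $C^k$-norm of $\psi_\lambda$ is $O((1+|\lambda|)^{2a-2})$ for each $k$. By \ref{exp} and \ref{osc}, for every $\alpha<(N-1)/d$,
\begin{equation}\label{decay}
|\hat\tau(\lambda)|\leq C\,(1+|\lambda|)^{2a-2-2\alpha},
\end{equation}
uniformly in $b$. For $b\leq\frac13$ and $d\geq3$ one has
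$$a+b-1=\frac{N-1}d+\frac{2-b}d+b-1\leq\frac{N-1}d-\frac19.$$
Take $\alpha=\frac{N-1}{d}-\frac1{18}$. For $|\lambda|\geq1$ the measure $|\hat\tau|\,\nu_b$ is then bounded by $C|\lambda|^{-2-1/9}d^2\lambda$, independently of $b$. So (\ref{four}) converges absolutely and uniformly, and it is continuous in $(b,t)$.

b) The map $(\ell',t)\mapsto\ell'+t\ell_1$, with $\ell'\in D_1$, is a local isomorphism near $(\ell_0,0)$. The construction in a) can be made with $\ell'$ as a parameter, and then $g$ is a family of functions with a non-degenerate critical point at the origin. The method of stationary phase gives the estimate in \ref{osc} with $\alpha=(N-1)/2$, uniformly in $\ell'$. Hence (\ref{decay}) holds uniformly in $\ell'$, and (\ref{four}) is continuous in $(b,\ell',t)$.
\end{proof}

\section{Bounds for the Hodge norm}

Fix a point $\ell_*\in D_1$. By \ref{pencil}, b), the extended function $E_b(\ell_*)$ tends to $E_0$ for $b\to0$. By \ref{nonzero} we can therefore choose $m\geq3$ with $E_{1/m}(\ell_*)\neq0$. From now on $b=1/m$ and $E=E_b$, and $\varphi$ is the function defined in section 2 for this $m$. By \ref{norm}
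$$\varphi=-\log|E|+\log\kappa.$$

\begin{lemma}\label{nodes}
The continuous extension of $E$ to $W_0\cup D_1$ has no zeros.
\end{lemma}

\begin{proof}
The zero set is a closed subset of the connected manifold $D_1$, and it does not contain $\ell_*$. We show that it is open in $D_1$. Near a point of $D_1$ choose coordinates $(t,w)\in\Delta\times\Delta^N$ with $D=\{t=0\}$. Since $E$ is continuous, we may assume that $\varphi+C_0\geq0$ for some constant $C_0$.

For $t\neq0$ the polydisk $\{t\}\times\Delta^N$ lies in $W_0$. By \ref{curv} the Laplacian of $\varphi(t,\cdot)$ on the polydisk of radius $\frac12$ is bounded, independently of $t$. Harnack's inequality gives a constant $C_1$ with
$$\varphi(t,w)+C_0\leq C_1\cdot(\varphi(t,w')+C_0+1)$$
for all $t\neq0$ and all $w,w'$ in the polydisk of radius $\frac14$. Hence $E(0,w)=0$ implies $E(0,w')=0$.
\end{proof}

\begin{lemma}\label{psh}
The function $\varphi$ extends to a plurisubharmonic function on $W$ which nowhere takes the value $-\infty$.
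\end{lemma}

\begin{proof}
By \ref{curv} it is plurisubharmonic on $W_0$, and by \ref{nodes} it is locally bounded near $D_1$. So it extends across $D_1$. The analytic set $D\setminus D_1$ has codimension at least two in $W$, and plurisubharmonic functions extend across such sets \cite{G-R}. For $\ell_0\in D$ the upper semicontinuity and \ref{pencil}, a), give
$$\varphi(\ell_0)\geq\limsup_{t\to0}\varphi(\ell_0+t\ell_1)>-\infty.$$
\end{proof}

In particular $\varphi$ is locally bounded above. A plurisubharmonic function with finite values need not be locally bounded below. Here this will follow from the regularity of the Gau\ss-Manin connection.

\begin{lemma}\label{bounded}
The function $\varphi$ is locally bounded on $W$.
\end{lemma}

\begin{proof}
Let $\pi:Y\to W$ be a proper birational morphism, an isomorphism over $W_0$, with $Y$ non-singular and with $\pi^{-1}(D)$ a normal crossing divisor. It is sufficient to bound $Q(\omega,\omega)$ near each point of $Y$. After a local Kummer covering we work on a polydisk with coordinates $w_1,\ldots,w_{N+1}$, where the boundary is $w_1\cdots w_k=0$ and where the local monodromies are unipotent, with logarithms $N_1,\ldots,N_k$. By \ref{psh} the pullback of $\varphi$ to this polydisk is plurisubharmonic, with finite values.

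Since $\omega$ is an algebraic section of a connection with regular singularities, it can be written in a flat frame as
$$\omega=\exp\Big(\sum_{j=1}^k\frac{\log w_j}{2\pi i}N_j\Big)\,s(w),$$
with $s$ meromorphic and with poles along the boundary. The $N_j$ are skew with respect to $Q$. So for $y_j=\log|w_j|$ one obtains
\begin{equation}\label{series}
Q(\omega,\omega)=\sum_I\Big(\sum_{p,q}c_{p,q,I}\,w^p\bar w^q\Big)\,y^I.
\end{equation}
The first sum is finite. The exponents in the inner sums are bounded below, and the inner sums converge absolutely on a punctured polydisk.

\begin{claim}\label{terms}
If $c_{p,q,I}\neq0$ and $j\leq k$, then either $p_j+q_j>0$, or $p_j+q_j=I_j=0$.
\end{claim}

Assume that this fails for some $j$. Among the non-zero terms consider those for which $e=p_j+q_j$ is minimal, and among them those for which $f=I_j$ is maximal. Then $e<0$, or $e=0$ and $f>0$. Writing $w_j=re^{i\vartheta}$ and fixing general values of the other coordinates, we find
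$$Q(\omega,\omega)=r^e(\log r)^f\cdot(R(\vartheta)+o(1))\quad\mbox{for }r\to0,$$
with a non-zero trigonometric polynomial $R$. So $\varphi$ tends to $-\infty$ for almost all $\vartheta$. It is bounded above, hence its mean value on the circle $|w_j|=r$ tends to $-\infty$. The submean inequality gives $\varphi=-\infty$ at the center, contradicting \ref{psh}. This proves \ref{terms}.

By \ref{terms} and by the absolute convergence, on a smaller polydisk the coefficient of $y^I$ in (\ref{series}) is bounded by a constant times $\prod_{I_j>0}|w_j|$. Hence $Q(\omega,\omega)$ is bounded.
\end{proof}

\begin{proof}[Proof of \ref{pot}]
Part i) is \ref{curv}. By (\ref{hom}) the difference $\varphi(\ell)-2b\log\|\ell\|$ is a function on $\check\PP^N$. By \ref{bounded} it is locally bounded, hence bounded.
\end{proof}

\begin{proof}[Proof of \ref{cor}, d)]
The action $(x,z,\ell)\mapsto(x,\sigma z,\sigma^m\ell)$ of $\C^*$ makes $\V$ equivariant, and $\mu_m$ acts by scalars. So ${\rm End}(\V)$ descends to a polarized complex variation of Hodge structures on $U$. The form $\Theta=i\partial\bar\partial\varphi$ descends as well. By \ref{psh} and \ref{bounded} it extends to a closed positive current on $\check\PP^N$ with bounded local potentials, whose class is a positive multiple of the hyperplane class.

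Let $Z\subset U$ be an irreducible subvariety of dimension $k>0$. On a desingularization of its closure, the measure $\Theta^k$ has positive total mass and puts no mass on proper analytic subsets \cite{B-T}. Hence $\Theta|_Z$ is positive definite at some non-singular point of $Z$. By the formula in the proof of \ref{curv}, the Higgs field of $\V$ is non-zero on every non-zero tangent vector of $Z$ at this point. Being nilpotent, it remains so on ${\rm End}(\V)$. A quasi-projective manifold carrying a polarized complex variation of Hodge structures with generically immersive period map is of logarithmic general type \cite{B-C}. We apply this to a desingularization of $Z$.
\end{proof}

\end{document}
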